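\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{goal}{MAIN GOAL}

\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\HH{\mathbb{H}}
\def\Sph{\mathbb{S}^{d-1}}
\def\En{\mathcal{E}}
\def\Sq{\mathcal{S}}
\def\eps{\varepsilon}
\def\dist{\operatorname{dist}}
\def\Imm{\operatorname{Im}}
\def\wh{\widehat}

\begin{document}

\title[The boundedness of homogeneous CZOs]
{On the boundedness of homogeneous Calder\'on-Zygmund operators of arbitrary dimension and codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $0<s<d$. We show that one homogeneous operator, the $s$-Riesz transform of any odd order $N\geq 4s+13$, is bounded in $L^2$ of a non-atomic measure precisely when the measure satisfies the Wolff ($s\notin\Z$) or Jones ($s\in\Z$) energy condition. This solves a problem of Jaye and Nazarov. We deduce that, for each measure, the Mateu-Prat-Verdera conjecture and the David-Semmes conjecture without regularity assumptions hold for almost every Euclidean structure on $\R^d$.
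\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $d\geq 2$ and $0<s<d$. A smooth odd function $\Omega$ on $\Sph$, scalar or vector valued, defines a \emph{homogeneous} $s$-dimensional Calder\'on-Zygmund operator (CZO) $T_\Omega$ with kernel $K(x)=|x|^{-s}\Omega(x/|x|)$. Given a locally finite Borel measure $\mu$, we call $T_\Omega$ bounded in $L^2(\mu)$ if
\begin{equation}\label{bdd}
\sup_{\eps>0}\int_{\R^d}\Bigl|\int_{|x-y|\geq\eps}K(x-y)f(y)\,d\mu(y)\Bigr|^2d\mu(x)\leq C\|f\|_{L^2(\mu)}^2
\end{equation}
for some $C>0$ and all compactly supported $f\in L^2(\mu)$. The \emph{$s$-Riesz transform of order $k$} is the operator $R_k$ with kernel $x^{\otimes k}/|x|^{s+k}$. The components of this kernel are the functions $x^\alpha/|x|^{s+k}$ with $|\alpha|=k$, so $R_1$ is the usual $s$-Riesz transform.

Put $\Theta_\mu(x,r)=r^{-s}\mu(B(x,r))$ and, when $s\in\Z$,
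$$\beta_\mu(x,r)^2=\inf_V\frac{1}{\mu(B(x,r))}\int_{B(x,r)}\Bigl(\frac{\dist(y,V)}{r}\Bigr)^2d\mu(y),$$
where $V$ runs over the affine $s$-planes. The \emph{energy} of $\mu$ is
$$\En(\mu)=\begin{cases}\displaystyle\int_{\R^d}\int_0^\infty\Theta_\mu(x,r)^2\,\frac{dr}{r}\,d\mu(x), & s\notin\Z\ \text{ (Wolff)},\\[10pt]
\displaystyle\int_{\R^d}\int_0^\infty\beta_\mu(x,r)^2\,\Theta_\mu(x,r)^2\,\frac{dr}{r}\,d\mu(x), & s\in\Z\ \text{ (Jones)}.\end{cases}$$
We say that $\mu$ satisfies the \emph{energy condition} if, for some $C>0$,
\begin{equation}\label{energy}
\sup_{x,r}\Theta_\mu(x,r)\leq C\quad\text{and}\quad\En(\mu|Q)\leq C\mu(Q)\ \text{ for all cubes }Q.
\end{equation}
(When $s\notin\Z$, the first inequality follows from the second.) Our main result is the following.

\begin{thm}\label{thm1}
Let $N\geq 4s+13$ be an odd integer, and let $\mu$ be a locally finite Borel measure on $\R^d$ without atoms. Then $R_N$ is bounded in $L^2(\mu)$ if and only if $\mu$ satisfies the energy condition \eqref{energy}.
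\end{thm}

Condition \eqref{energy} is known to imply the boundedness of every CZO with a smooth odd kernel, homogeneous or not. This is due to Mateu, Prat and Verdera \cite{MPV} for $s\notin\Z$, and to Girela-Sarri\'on \cite{G} for $s\in\Z$. The new part of the theorem is the necessity.

Jaye and Nazarov \cite{JN} derived \eqref{energy}, for $s\notin\Z$, from the boundedness of \emph{all} CZOs with odd kernels. Jaye, Nazarov and Tolsa \cite{JNT} did the same for every $s$, using only kernels of the form $\psi(|x|)x/|x|^{s+1}$. Both proofs begin, as that of David and Semmes \cite{DS} does, by attaching an independent random sign to each scale of the kernel. Homogeneous kernels do not permit this, and the problem of whether all of them together force \eqref{energy} was posed in \cite{JN}. Theorem \ref{thm1} shows that they do, that an explicit finite list of scalar kernels is enough, and that the same holds in integer dimensions.\\

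The central question in the subject is whether $R_1$ alone is enough. For $s\notin\Z$ this is the Mateu-Prat-Verdera conjecture, and for $s\in\Z$ it is the David-Semmes problem for general measures. A positive answer was given for $s\in(0,1)$ in \cite{MPV}, for $s\in(d-1,d)$ by Jaye, Nazarov, Reguera and Tolsa \cite{JNRT}, for $s=1$ in the plane by Azzam and Tolsa \cite{AT}, and for $s=d-1$ by D\k{a}browski and Tolsa \cite{DT,Tol}. For Ahlfors-David regular measures, Vihtil\"a \cite{Vih} excluded non-integer $s$, and a recent preprint of OpenAI \cite{O} treats the integers $2\leq s\leq d-2$. Those two arguments rely on a lower bound for the density.

The definition of $R_1$ involves a choice of Euclidean structure, while the validity of \eqref{energy} does not depend on that choice. Our second theorem answers the question, for all $s$ and $d$, when the structure is generic. Let $\mathcal P$ be the open cone of positive definite symmetric $d\times d$ matrices. For $G\in\mathcal P$, write $R^G$ for the $s$-Riesz transform of the inner product $\langle Gx,y\rangle$, that is, the CZO with kernel
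$$\frac{x}{\langle Gx,x\rangle^{(s+1)/2}}.$$
Call a subset of $\mathcal P$ \emph{thin} if it lies in the zero set of a real analytic function on $\mathcal P$ that is not identically zero. Thin sets are nowhere dense and have Lebesgue measure zero.

\begin{thm}\label{thm2}
Suppose that $\mathcal G\subset\mathcal P$ is not thin. Then there are finitely many $G_1,\dots,G_n\in\mathcal G$ such that \eqref{energy} holds for every non-atomic measure $\mu$ for which $R^{G_1},\dots,R^{G_n}$ are bounded in $L^2(\mu)$.

In particular, if a non-atomic measure $\mu$ fails \eqref{energy}, then $R^G$ is unbounded in $L^2(\mu)$ for every $G$ outside a thin set.
\end{thm}

\begin{cor}\label{cor}
Let $E\subset\R^d$ be a Borel set with $0<\mathcal H^s(E)<\infty$, and put $\mu=\mathcal H^s|E$. Suppose either that $R_N$ is bounded in $L^2(\mu)$ for some odd $N\geq4s+13$, or that $R^G$ is bounded in $L^2(\mu)$ for all $G$ in a set of positive Lebesgue measure. Then $s\in\Z$ and $E$ is $s$-rectifiable.
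\end{cor}

No assumption is made on the lower density of $E$. For $R_1$ and $s\geq d-1$, the corresponding statements are the theorems of Eiderman-Nazarov-Volberg \cite{ENV} and Nazarov-Tolsa-Volberg \cite{NTV}. For $s=1$ in the plane, the David-L\'eger theorem \cite{Leg} was extended to the kernels $x_1^k/|x|^{k+1}$, $k$ odd, by Chousionis, Mateu, Prat and Tolsa \cite{CMPT}.

We stress that we do not prove either conjecture for a Euclidean structure prescribed in advance, since the thin set in Theorem \ref{thm2} depends on $\mu$. The theorem reduces both conjectures to the statement that the boundedness of $R^G$ survives small perturbations of $G$.\\

The proof is a symmetrization argument in the tradition of Melnikov's curvature \cite{Mel}. For $s>1$, the symmetrization of the Riesz kernel over three points changes sign (see Farag \cite{F}). We give up pointwise positivity, and ask only for a kernel with the same symmetrization that is \emph{positive definite} in two of the points when the third is frozen. This notion of positivity is borrowed from the three-point bounds of Bachoc and Vallentin \cite{BV} for spherical codes. It leads here to an exact formula, valid in every dimension:
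$$\sum_{k\text{ odd}}(4s+14-k)\,a_k\|R_k\mu\|^2_{L^2(\mu)}=\text{a sum of squares},\qquad a_k>0.$$
The right hand side controls the square function of \cite{JNT}, and only finitely many terms on the left are positive. The formula comes from an elementary identity for the angles of a triangle (Lemma \ref{triangle}). To pass from the square function to the energy, we quote the main estimate of \cite{JNT}.

\section{Preliminaries}

\subsection{Notation}
\begin{itemize}
\item An odd integer $N\geq4s+13$ is fixed. The letters $C,c$ stand for positive constants that may depend on $d$, $s$, $N$, and the function $\varphi$ below. Any further dependence is shown in parentheses.
\item All measures are non-negative, Borel, and locally finite. A measure is \emph{tame} if it has a bounded, compactly supported density with respect to Lebesgue measure.
\item For a tame measure $\mu$, we set $T_\Omega\mu=K*\mu$. As $s<d$, this is a bounded function and no truncation is needed.
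\item Tensors carry the Euclidean norm, so $\langle u^{\otimes k},v^{\otimes k}\rangle=\langle u,v\rangle^k$. Contracting two indices turns the kernel of $R_{k+2}$ into that of $R_k$. Hence, for tame $\mu$,
\begin{equation}\label{contract}|R_k\mu|\leq\sqrt d\,|R_{k+2}\mu|.\end{equation}
The same inequality holds for the truncated operators with respect to any measure.
\item Integrals over $\Sph$ are taken with respect to normalized surface measure.
\end{itemize}

\subsection{The results that we quote}

Fix a non-increasing function $\varphi\in C^\infty([0,\infty))$ that equals $1$ on $[0,1]$ and is supported in $[0,2)$. Set
$$\Sq(\mu)=\int_{\R^d}\int_0^\infty\Bigl|\int_{\R^d}\frac{x-y}{t^{s+1}}\varphi\Bigl(\frac{|x-y|}{t}\Bigr)d\mu(y)\Bigr|^2\frac{dt}{t}\,d\mu(x).$$

\begin{thm}[\cite{MPV,G}]\label{suff}
If $\mu$ satisfies \eqref{energy}, then \eqref{bdd} holds for every odd $K\in C^\infty(\R^d\setminus\{0\})$ such that $|\partial^\alpha K(x)|\leq C(\alpha)|x|^{-s-|\alpha|}$ for all $\alpha$.
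\end{thm}

\begin{thm}[\cite{JNT}]\label{jnt}
There is a constant $C$ such that $\En(\mu)\leq C\Sq(\mu)$ for every finite measure $\mu$ with $\sup_{x,r}\Theta_\mu(x,r)<\infty$.
\end{thm}

In the numbering of the arXiv version of \cite{JNT}, the first statement is recorded in Sections 1.1 and 1.2. The second consists of Theorems 3.1 and 3.2, combined with the comparisons between dyadic and continuous quantities in Sections 2.4 and 3.1.

Our last quoted result is used only for Corollary \ref{cor}. It is a special case of Theorem 2.6 of Edelen, Naber and Valtorta \cite{EdNV}.

\begin{thm}[\cite{EdNV}]\label{reif}
Let $s\in\Z$. There are constants $c_1,C_1>0$ with the following property. If $\nu$ is a measure supported in $B(0,1)$, $M>0$, and
$$\int_0^2\beta_\nu(x,r)^2\,\Theta_\nu(x,r)\,\chi_{\{\Theta_\nu(x,r)>c_1M\}}\frac{dr}{r}\leq M\quad\text{for $\nu$-almost every }x,$$
then $\nu(\R^d\setminus\Gamma)\leq C_1M$ for some closed $s$-rectifiable set $\Gamma$.
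\end{thm}

\subsection{Growth of the measure}

The next fact goes back to David \cite{Dav}. We include a short proof for the kernels at hand.

\begin{lem}\label{growth}
If $\mu$ has no atoms and either $R_N$ or some $R^G$ is bounded in $L^2(\mu)$, then $\sup_{x,r}\Theta_\mu(x,r)<\infty$.
\end{lem}

\begin{proof}
By \eqref{contract}, the boundedness of $R_N$ implies that of $R_1$. So in both cases \eqref{bdd} holds for a kernel $K(x)=h(x)x$, where $h$ is even and $h(x)\geq c(h)|x|^{-s-1}$. Take a ball $B$ of radius $r$, and put $g(x)=\int_B\frac{x-z}{|x-z|}d\mu(z)$. Since $|g|\leq\mu(B)$, the integral
$$\iint_{x,y\in B,\ |x-y|\geq\eps}\langle K(x-y),g(x)-g(y)\rangle\,d\mu(x)\,d\mu(y)$$
is at most $C(\mu,h)\mu(B)^2$. If $\alpha$ denotes the angle at $z$ of the triangle $xyz$, then
$$\Bigl\langle x-y,\frac{x-z}{|x-z|}-\frac{y-z}{|y-z|}\Bigr\rangle=(|x-z|+|y-z|)(1-\cos\alpha),$$
which is at least $|x-y|(1-\cos\alpha)$. Almost every triple consists of distinct points, so by symmetry $\alpha\geq\pi/3$ on a subset of $B^3$ of measure at least $\mu(B)^3/3$. Letting $\eps\to0$, we get $r^{-s}\mu(B)^3\leq C(\mu,h)\mu(B)^2$.
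\end{proof}

\section{From general measures to tame ones}

\begin{lem}\label{reduce}
Let $T_\Omega$ be a homogeneous CZO such that
$$\Sq(\nu)\leq C(\Omega)\|T_\Omega\nu\|^2_{L^2(\nu)}\quad\text{for all tame }\nu.$$
If $\Lambda=\sup_{x,r}\Theta_\mu(x,r)<\infty$ and $T_\Omega$ is bounded in $L^2(\mu)$, then $\mu$ satisfies \eqref{energy}.
\end{lem}

\begin{proof}
Fix a cube $Q$ and put $\nu=\mu|Q$. Let $\phi_\eps$ be the uniform probability density on $B(0,\eps/4)$. The measure $\nu_\eps=\phi_\eps*\nu$ is tame, and $T_\Omega\nu_\eps=(K*\phi_\eps)*\nu$. We have $|K*\phi_\eps|\leq C(\Omega)\eps^{-s}$ everywhere. Moreover, if $|x'-x|<\eps/4$ and $|x-y|\geq\eps$, then
$$|K*\phi_\eps(x'-y)-K(x-y)|\leq\frac{C(\Omega)\,\eps}{|x-y|^{s+1}}.$$
Consequently, for $|x'-x|<\eps/4$,
$$\Bigl|T_\Omega\nu_\eps(x')-\int_{|x-y|\geq\eps}K(x-y)\,d\nu(y)\Bigr|\leq C(\Omega)\Lambda.$$
Integrating against $\phi_\eps(x'-x)\,dx'\,d\nu(x)$, and using \eqref{bdd} with $f=\chi_Q$, we find that
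$$\Sq(\nu_\eps)\leq C(\Omega)\|T_\Omega\nu_\eps\|^2_{L^2(\nu_\eps)}\leq C(\Omega,\mu)\,\mu(Q).$$
As $\eps\to0$, the measures $\nu_\eps$ converge weakly to $\nu$, and for each $t$ the innermost integral in $\Sq(\nu_\eps)$ converges uniformly in $x$. Fatou's lemma in the variable $t$ gives $\Sq(\nu)\leq C(\Omega,\mu)\mu(Q)$. Now apply Theorem \ref{jnt}.
\end{proof}

For a real odd function $\Omega$ on $\Sph$ with spherical harmonic expansion $\Omega=\sum_{j\text{ odd}}H_j$, define the Sobolev norm
$$\|\Omega\|_*=\Bigl(\sum_{j\text{ odd}}j^{2d+8}\|H_j\|^2_{L^2(\Sph)}\Bigr)^{1/2}.$$

\begin{goal}
Prove the following two estimates for every tame measure $\mu$.

(\textbf{A}) (Control of the square function)
$$\Sq(\mu)\leq C\|R_N\mu\|^2_{L^2(\mu)}.$$

(\textbf{B}) (Control of all homogeneous operators) For every smooth odd $\Omega:\Sph\to\R$,
$$\|T_\Omega\mu\|_{L^2(\mu)}\leq C\|\Omega\|_*\|R_N\mu\|_{L^2(\mu)}.$$
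\end{goal}

Theorem \ref{thm1} follows from (\textbf{A}), Lemmas \ref{growth} and \ref{reduce}, and Theorem \ref{suff}. Estimate (\textbf{B}) will be needed for Theorem \ref{thm2}.

\section{An identity for triangles}

We write a point of the upper half-plane $\HH$ as $\zeta=e^{\sigma+i\theta}$, with $\sigma\in\R$ and $0<\theta<\pi$, and identify it with the triangle with vertices $0,1,\zeta$. The map
$$\gamma(\zeta)=\frac1{1-\zeta}$$
has order three, and up to a similarity it relabels the vertices cyclically. In particular, the arguments of $\zeta$, $\gamma\zeta$ and $\gamma^2\zeta$ are the three angles of the triangle. Being a M\"obius automorphism of $\HH$, $\gamma$ preserves the hyperbolic area $dm=\sin^{-2}\theta\,d\sigma\,d\theta$.

Consider the Poisson kernel
$$p(\zeta)=\frac{\Imm\zeta}{|1-\zeta|^2}=\frac{\sin\theta}{2(\cosh\sigma-\cos\theta)}.$$
With primes denoting derivatives in $\theta$ at fixed $\sigma$, we define
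\begin{align*}
P(\zeta)&=-5\sin^5\theta\cos^3\theta\,(p'+p''')+3\sin^6\theta\;p'',\\
U(\zeta)&=6\sin^5\theta\cos\theta\,(5\sin^2\theta-1).
\end{align*}
Three features of these functions will matter. The function $U$ does not depend on $\sigma$ and is odd about $\theta=\pi/2$, which will produce odd homogeneous kernels. It is negative for small $\theta$, which will make finitely many of those kernels suffice. Finally, the Fourier transform of $P$ in $\sigma$ has the positivity property stated in Lemma \ref{Ppos}.

\begin{lem}\label{triangle}
For every $\zeta\in\HH$,
$$\sum_{j=0}^2P(\gamma^j\zeta)=\sum_{j=0}^2U(\gamma^j\zeta).$$
\end{lem}

\begin{proof}
Put $\kappa=\cot\theta$. Then $p'=\kappa p-2p^2$ and $\kappa'=-1-\kappa^2$, whence
\begin{equation}\label{derivs}
p''=8p^3-6\kappa p^2-p,\qquad -(p'+p''')=6p^2(8p^2-8\kappa p+\kappa^2-1).
\end{equation}
Let $\theta_j=\arg\gamma^j\zeta$, and set
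$$t_j=\sin^2\theta_j,\quad L=\tfrac12(t_0+t_1+t_2),\quad D=\sin\theta_0\sin\theta_1\sin\theta_2,\quad Z=D^2.$$
By the laws of sines and cosines, at the point $\gamma^j\zeta$ we have
\begin{equation}\label{laws}
p=\frac{D}{t_j},\qquad\kappa=\frac{L-t_j}{D},\qquad\kappa^2=\frac1{t_j}-1.
\end{equation}
The last two formulas show that $t_j$ is a root of
\begin{equation}\label{cubic}t^3-2Lt^2+(L^2+Z)t-Z.\end{equation}
This polynomial can differ from $\prod_j(t-t_j)$ only in the coefficient of $t$, and the two share a non-zero root. So they coincide, and the power sums $\Sigma_n=\sum_jt_j^n$ are
\begin{gather*}
\Sigma_{-1}=1+L^2/Z,\qquad\Sigma_0=3,\qquad\Sigma_1=2L,\\
\Sigma_2=2L^2-2Z,\qquad\Sigma_3=2L^3-6LZ+3Z.
\end{gather*}

We begin with $P$. Substituting \eqref{laws} into \eqref{derivs} gives
\begin{align*}
P(\gamma^j\zeta)={}&30D(L-t_j)(1-t_j)\Bigl(\frac{8Z}{t_j}+1-8L+6t_j\Bigr)\\&+3D(8Z-6Lt_j+5t_j^2).
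\end{align*}
For $n=-1,0,1$, the sum $\sum_j(L-t_j)(1-t_j)t_j^n$ equals $L^3/Z-3$, $L-2Z$, and $5Z-4LZ$ respectively. Therefore
\begin{equation}\label{sumP}\begin{split}
\sum_jP(\gamma^j\zeta)&=30D(8L^3-8L^2+L+4Z-8LZ)+3D(14Z-2L^2)\\
&=6D(40L^3-41L^2+5L+27Z-40LZ).
\end{split}\end{equation}

Turning to $U$, put $q_n=D^{-1}\sum_jt_j^n\cot\theta_j=(L\Sigma_n-\Sigma_{n+1})/Z$. Then $q_0=L/Z$, $q_1=2$, and $q_2=4L-3$. By \eqref{cubic},
$$q_{n+3}=2Lq_{n+2}-(L^2+Z)q_{n+1}+Zq_n,$$
so
$$q_3=6L^2-5L-2Z,\qquad q_4=8L^3-7L^2+5Z-8LZ.$$
Hence $\sum_jU(\gamma^j\zeta)=6D(5q_4-q_3)$ agrees with \eqref{sumP}.
\end{proof}

For a function $f$ on $\HH$, write $\wh f(\theta,\tau)=\int_\R f(e^{\sigma+i\theta})e^{-i\tau\sigma}d\sigma$.

\begin{lem}\label{Ppos}
The function $P$ belongs to $L^1(m)$. For $0<\theta<\pi/2$ and $\tau\in\R$,
\begin{align*}
\wh P(\theta,\tau)+\wh P(\pi-\theta,\tau)&\geq0,\\
\wh P(\theta,\tau)-\wh P(\pi-\theta,\tau)&\geq5\sin^5\theta\cos^3\theta\;e^{-\theta|\tau|}.
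\end{align*}
\end{lem}

\begin{proof}
The classical formula for the Poisson kernel of a strip reads
$$\wh p(\theta,\tau)=\pi\,\frac{\sinh((\pi-\theta)\tau)}{\sinh\pi\tau}.$$
Both $p$ and $|\kappa|$ are at most $1/\sin\theta$, so \eqref{derivs} gives $|P|\leq Cp\sin^2\theta$. Since $\int_\R p\,d\sigma=\pi-\theta$, we conclude that $P\in L^1(m)$.

Differentiating $\wh p$ in $\theta$, we obtain
\begin{align*}
\wh P(\theta,\tau)=\frac{\pi\tau}{\sinh\pi\tau}\Bigl[&5\sin^5\theta\cos^3\theta\,(1+\tau^2)\cosh((\pi-\theta)\tau)\\&+3\sin^6\theta\;\tau\sinh((\pi-\theta)\tau)\Bigr].
\end{align*}
For $\theta<\pi/2$, both terms in the bracket are non-negative. When $\theta$ is replaced by $\pi-\theta$, neither term increases in absolute value, and the first changes sign. Both claims follow, because
$$\frac{\pi\tau\cosh((\pi-\theta)\tau)}{\sinh\pi\tau}\geq e^{-\theta|\tau|}\,\pi\tau\coth\pi\tau\geq e^{-\theta|\tau|}.\qedhere$$
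\end{proof}

\section{The shape function of a measure}

In this section and the next two, $\mu$ is a tame measure. Its \emph{shape function} is
$$F(\zeta)=\iiint\frac{(\Imm\zeta)^s}{|(z-x)-\zeta(y-x)|^{2s}}\,d\mu(x)\,d\mu(y)\,d\mu(z),\qquad\zeta\in\HH,$$
where the norm in the denominator is that of $\mathbb C^d$.

\begin{lem}\label{Fbasic}
The function $F$ is bounded, $\sup_\theta\int_\R F(e^{\sigma+i\theta})\,d\sigma<\infty$, and $F\circ\gamma=F$.
\end{lem}

\begin{proof}
Write $\zeta=X+iY$ and $w=x+X(y-x)$. The denominator is $(|z-w|^2+Y^2|x-y|^2)^s$. Fix $0<\eta<\min(s,d-s)$. For either choice of sign, $\mu(B(w,r))\leq C(\mu)r^{s\pm\eta}$ for all $w$ and $r$. Hence
$$\int\frac{d\mu(z)}{(|z-w|^2+h^2)^s}\leq C(\mu)h^{-s\pm\eta}\quad\text{for all }h>0.$$
The integrals $\iint|x-y|^{-s\pm\eta}d\mu(x)d\mu(y)$ are finite, so
$$F(\zeta)\leq C(\mu)\min(Y^\eta,Y^{-\eta}).$$
As $Y=e^\sigma\sin\theta$, this proves the first two assertions.

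For the third, note that $\Imm\gamma\zeta=\Imm\zeta/|1-\zeta|^2$ and
$$(z-x)-\gamma(\zeta)(y-x)=-\frac{(y-z)-\zeta(x-z)}{1-\zeta}.$$
Thus replacing $\zeta$ by $\gamma\zeta$ only permutes the variables of integration.
\end{proof}

For an integer $k\geq0$ and $\tau\in\R$, set
$$R_{k,\tau}\mu(x)=\int\frac{(x-y)^{\otimes k}}{|x-y|^{s+k+i\tau}}\,d\mu(y),\qquad I_k(\tau)=\|R_{k,\tau}\mu\|^2_{L^2(\mu)},$$
so that $I_k(0)=\|R_k\mu\|^2_{L^2(\mu)}$. Put also
$$g_k(\tau)=\frac{2^{k-1}}{k!\,\Gamma(s)}\Bigl|\Gamma\Bigl(\frac{s+k+i\tau}2\Bigr)\Bigr|^2.$$

\begin{lem}\label{Fhat}
For $0<\theta<\pi$ and $\tau\in\R$,
$$\wh F(\theta,\tau)=\sin^s\theta\sum_{k\geq0}\cos^k\theta\;g_k(\tau)I_k(\tau),$$
and the series converges absolutely.
\end{lem}

\begin{proof}
Let $u=x-y$, $v=x-z$, $\rho=\log(|v|/|u|)$, and $b=\langle u,v\rangle/(|u||v|)$. The integrand in the definition of $F$ equals
$$\frac{\sin^s\theta}{|u|^s|v|^s}\cdot\frac1{(2\cosh(\sigma-\rho)-2b\cos\theta)^s},$$
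and the second factor has the binomial expansion
$$\sum_{k\geq0}\frac{\Gamma(s+k)}{k!\,\Gamma(s)}\,\frac{(2b\cos\theta)^k}{(2\cosh(\sigma-\rho))^{s+k}}.$$
The sum of the absolute values of these terms is no larger than $(2\cosh(\sigma-\rho)-2|\cos\theta|)^{-s}$. Since $|u|^{-s}|v|^{-s}$ is integrable with respect to $\mu\times\mu\times\mu$, we may integrate term by term in $\sigma,x,y,z$. Euler's beta integral gives
$$\int_\R\frac{e^{-i\tau\sigma}\,d\sigma}{(2\cosh(\sigma-\rho))^{a}}=e^{-i\tau\rho}\,\frac{|\Gamma(\frac{a+i\tau}2)|^2}{2\Gamma(a)},\qquad a>0.$$
It remains to observe that
$$\frac{b^ke^{-i\tau\rho}}{|u|^s|v|^s}=\frac{\langle u^{\otimes k},v^{\otimes k}\rangle}{|u|^{s+k-i\tau}\,|v|^{s+k+i\tau}},$$
and that the integral of this expression in $y$ and $z$ is $|R_{k,\tau}\mu(x)|^2$.
\end{proof}

\section{The sum of squares}

We now integrate Lemma \ref{triangle} against the shape function. With $\mathrm B$ denoting the beta function, define
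\begin{gather*}
a_k=\frac{6\,g_k(0)}{s+k+6}\,\mathrm B\Bigl(\frac{s+4}2,\frac{k+2}2\Bigr),\\
w_k(\tau)=\frac{g_k(\tau)}{2\pi}\int_0^{\pi/2}\bigl[\wh P(\theta,\tau)+(-1)^k\wh P(\pi-\theta,\tau)\bigr]\sin^{s-2}\theta\cos^k\theta\,d\theta.
\end{gather*}
These coefficients depend on neither $d$ nor $\mu$. By Lemma \ref{Ppos}, $w_k\geq0$ for every $k$.

\begin{prop}\label{sos}
For every tame measure $\mu$,
\begin{equation}\label{identity}
\sum_{k\text{ odd}}(4s+14-k)\,a_kI_k(0)=\sum_{k\geq0}\int_\R w_k(\tau)I_k(\tau)\,d\tau,
\end{equation}
and both sides converge absolutely.
\end{prop}

\begin{proof}
Lemmas \ref{Ppos} and \ref{Fbasic}, along with the bound $|U|\leq24\sin^5\theta$, show that $PF$ and $UF$ lie in $L^1(m)$. Both $F$ and $m$ are invariant under $\gamma$, so Lemma \ref{triangle} yields
$$\int_\HH UF\,dm=\int_\HH PF\,dm.$$

For fixed $\theta$, the functions $P$ and $F$ are bounded and integrable in $\sigma$, and $\wh P$ is real. By Parseval's formula,
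$$\int_\HH PF\,dm=\frac1{2\pi}\int_0^\pi\int_\R\wh P(\theta,\tau)\wh F(\theta,\tau)\,d\tau\,\frac{d\theta}{\sin^2\theta}.$$
Combine the contributions of $\theta$ and $\pi-\theta$, and then insert the series from Lemma \ref{Fhat}. By Lemma \ref{Ppos} every resulting term is non-negative, so Tonelli's theorem gives the right hand side of \eqref{identity}.

The function $U$ depends only on $\theta$, and changes sign when $\theta$ is replaced by $\pi-\theta$. Hence
$$\int_\HH UF\,dm=6\int_0^{\pi/2}\sin^3\theta\cos\theta\,(5\sin^2\theta-1)\bigl[\wh F(\theta,0)-\wh F(\pi-\theta,0)\bigr]d\theta.$$
The expression in square brackets is bounded in $\theta$, and it equals the series $2\sin^s\theta\sum_{k\text{ odd}}\cos^k\theta\,g_k(0)I_k(0)$ of non-negative terms. We may therefore integrate term by term, and the resulting series converges absolutely. Finally,
\begin{multline*}
\int_0^{\pi/2}\sin^{s+3}\theta\cos^{k+1}\theta\,(5\sin^2\theta-1)\,d\theta\\=\frac12\,\mathrm B\Bigl(\frac{s+4}2,\frac{k+2}2\Bigr)\Bigl(\frac{5(s+4)}{s+k+6}-1\Bigr),
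\end{multline*}
and the last factor is $(4s+14-k)/(s+k+6)$.
\end{proof}

Crude bounds on the coefficients are all that we need.

\begin{lem}\label{crude}
For every odd $k\geq1$,
$$I_k(0)+\int_{|\tau|\leq\sqrt k}I_k(\tau)\,d\tau\leq Ck^4\|R_N\mu\|^2_{L^2(\mu)}.$$
\end{lem}

\begin{proof}
An odd integer $k>N$ satisfies $k\geq4s+15$. Move the terms with $k>N$ to the right hand side of \eqref{identity}, and estimate the remaining ones by \eqref{contract}. This gives
\begin{equation}\label{moved}
\sum_{k>N,\ k\text{ odd}}(k-4s-14)\,a_kI_k(0)+\sum_{k\geq0}\int_\R w_kI_k\,d\tau\leq CI_N(0),
\end{equation}
where every term on the left is non-negative.

By the duplication formula and Stirling's formula,
$$g_k(0)=\frac{\sqrt\pi\,\Gamma(\frac{s+k}2)^2}{2\Gamma(s)\Gamma(\frac{k+1}2)\Gamma(\frac{k+2}2)}\geq ck^{s-3/2},$$
while $\mathrm B(\frac{s+4}2,\frac{k+2}2)\geq ck^{-(s+4)/2}$. So for odd $k>N$,
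$$(k-4s-14)\,a_k\geq ck^{(s-7)/2}\geq ck^{-4}.$$
This proves the bound on $I_k(0)$ for $k>N$. For $k\leq N$, that bound follows from \eqref{contract}.

Now let $k$ be odd and $|\tau|\leq\sqrt k$. The product formula for the gamma function shows that
$$\frac{g_k(0)}{g_k(\tau)}=\prod_{n\geq0}\Bigl(1+\frac{\tau^2}{(s+k+2n)^2}\Bigr)\leq\exp\Bigl(\sum_{n\geq0}\frac{k}{(k+2n)^2}\Bigr)\leq C.$$
Thus, by Lemma \ref{Ppos},
$$w_k(\tau)\geq ck^{s-3/2}\int_0^{1/\sqrt k}\sin^{s+3}\theta\cos^{k+3}\theta\;e^{-\theta|\tau|}\,d\theta\geq ck^{(s-7)/2}\geq ck^{-4}.$$
Another appeal to \eqref{moved} completes the proof.
\end{proof}

\section{From the sum of squares to the main goal}

We shall recover a spherical harmonic from a high tensor power at only a polynomial cost.

\begin{lem}\label{funk}
Let $j$ and $k$ be odd with $k\geq j^2$, and let $H$ be a spherical harmonic of degree $j$. There is a tensor $W$ with
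$$|W|\leq Ck^{(d-1)/2}\|H\|_{L^2(\Sph)}$$
such that $H(\omega)=\langle\omega^{\otimes k},W\rangle$ for all $\omega\in\Sph$.
\end{lem}

\begin{proof}
The Funk-Hecke formula states that
$$\int_{\Sph}\langle\omega,\xi\rangle^kH(\xi)\,d\xi=\lambda_{k,j}H(\omega),\qquad\lambda_{k,j}=\frac{\Gamma(\frac d2)\,k!}{2^k\,(\frac{k-j}2)!\;\Gamma(\frac{k+j+d}2)}.$$
Take $W=\lambda_{k,j}^{-1}\int_{\Sph}\xi^{\otimes k}H(\xi)\,d\xi$. As $|\xi^{\otimes k}|=1$, we only have to bound $\lambda_{k,j}$ from below. First,
$$\lambda_{k,1}=\int_{\Sph}\xi_1^{k+1}d\xi\geq ck^{-(d-1)/2}.$$
Second, for odd $i<j$,
$$\frac{\lambda_{k,i}}{\lambda_{k,i+2}}=1+\frac{2i+d}{k-i}\leq\exp\Bigl(\frac{2(2j+d)}k\Bigr).$$
There are fewer than $j/2$ such indices, so $\lambda_{k,j}\geq e^{-2-d}\lambda_{k,1}$.
\end{proof}

\begin{proof}[Proof of \textup{(\textbf{A})}]
Applying Lemma \ref{funk} to the coordinate functions gives $I_1(\tau)\leq Ck^{d-1}I_k(\tau)$ for all odd $k$. By Lemma \ref{crude},
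\begin{equation}\label{poly}
\int_{|\tau|\leq\sqrt k}I_1(\tau)\,d\tau\leq Ck^{d+3}\|R_N\mu\|^2_{L^2(\mu)}\quad\text{for all odd }k.
\end{equation}
For fixed $x$, the function
$$h_x(t)=\int\frac{x-y}{t^{s+1}}\varphi\Bigl(\frac{|x-y|}t\Bigr)d\mu(y)$$
is bounded, and integrable with respect to $dt/t$. Its Mellin transform is
$$\int_0^\infty h_x(t)\,t^{-i\tau}\frac{dt}t=\Phi(\tau)R_{1,\tau}\mu(x),\quad\text{where }\ \Phi(\tau)=\int_0^\infty r^{s+1+i\tau}\varphi(r)\frac{dr}r.$$
Plancherel's theorem now yields
$$\Sq(\mu)=\frac1{2\pi}\int_\R|\Phi(\tau)|^2I_1(\tau)\,d\tau.$$
The function $\rho\mapsto e^{(s+1)\rho}\varphi(e^\rho)$ is in the Schwartz class, so $\Phi$ decays faster than any power of $|\tau|$. Together with \eqref{poly}, this proves (\textbf{A}), and with it Theorem \ref{thm1}.
\end{proof}

\begin{proof}[Proof of \textup{(\textbf{B})}]
Since $\Omega$ is smooth, the series $\Omega=\sum_{j\text{ odd}}H_j$ converges uniformly. Lemmas \ref{funk} and \ref{crude} with $k=j^2$ give
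$$\|T_{H_j}\mu\|_{L^2(\mu)}\leq Cj^{d+3}\|H_j\|_{L^2(\Sph)}\|R_N\mu\|_{L^2(\mu)}.$$
Sum over $j$ and use the Cauchy-Schwarz inequality.
\end{proof}

\section{Changing the Euclidean structure}

For $G\in\mathcal P$ and $1\leq i\leq d$, put $\Omega_{G,i}(\omega)=\omega_i\langle G\omega,\omega\rangle^{-(s+1)/2}$. The operators $T_{\Omega_{G,i}}$ are the components of $R^G$. Let $\mathcal X$ be the Hilbert space of real odd functions on $\Sph$ with finite norm $\|\cdot\|_*$. The odd functions in $C^{d+4}(\Sph)$ embed continuously in $\mathcal X$.

\begin{lem}\label{dense}
If $\mathcal G\subset\mathcal P$ is not thin, then the functions $\Omega_{G,i}$, with $G\in\mathcal G$ and $1\leq i\leq d$, span a dense subspace of $\mathcal X$.
\end{lem}

\begin{proof}
Suppose that $h\in\mathcal X$ is orthogonal to all of these functions. Expanding the binomial series in the Banach algebra $C^{d+4}(\Sph)$, we see that $G\mapsto\langle h,\Omega_{G,i}\rangle_*$ is real analytic on $\mathcal P$. It vanishes on $\mathcal G$, and therefore everywhere.

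Take $G=\mathrm{Id}+t\,\xi\otimes\xi$, with $\xi\in\R^d$ and $t$ small. Then
$$\sum_i\xi_i\Omega_{G,i}(\omega)=\sum_{n\geq0}\binom{-(s+1)/2}{n}t^n\langle\omega,\xi\rangle^{2n+1}.$$
None of the binomial coefficients is zero, so $h$ is orthogonal to $\langle\,\cdot\,,\xi\rangle^{2n+1}$ for all $n$ and $\xi$. These functions span the odd polynomials, whence $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Fix $\delta>0$. By Lemma \ref{dense}, there are $G_1,\dots,G_n\in\mathcal G$ such that each of the $d^N$ components of $\omega^{\otimes N}$ lies within $\delta$, in $\mathcal X$, of a linear combination of the functions $\Omega_{G_l,i}$. Applying (\textbf{B}) to the differences, we get
$$\|R_N\nu\|_{L^2(\nu)}\leq C(\mathcal G,\delta)\sum_{l=1}^n\|R^{G_l}\nu\|_{L^2(\nu)}+C\delta\|R_N\nu\|_{L^2(\nu)}$$
for every tame $\nu$. The left hand side is finite, so choosing $\delta$ with $C\delta\leq\frac12$ allows us to absorb the last term. By (\textbf{A}), the vector valued operator $(R^{G_1},\dots,R^{G_n})$ then satisfies the hypothesis of Lemma \ref{reduce}. That lemma and Lemma \ref{growth} prove the first assertion.

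For the second, let $\mathcal G$ be the set of all $G$ for which $R^G$ is bounded in $L^2(\mu)$. If $\mathcal G$ were not thin, then $\mu$ would satisfy \eqref{energy}.
\end{proof}

\section{Rectifiability}

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorem \ref{thm1} or Theorem \ref{thm2}, $\mu$ satisfies \eqref{energy}. The quantities $\Theta_\nu^2$ and $\beta_\nu^2\Theta_\nu^2$ are monotone in the measure $\nu$. So if $E'\subset E$ is compact with $\mathcal H^s(E')>0$, then $\nu=\mathcal H^s|E'$ has finite energy. By the upper density theorem (Theorem 6.2 in \cite{Mat}), we also have
\begin{equation}\label{upper}
\limsup_{r\to0}\Theta_\nu(x,r)\geq c\quad\text{for $\nu$-almost every }x.
\end{equation}
If $s\notin\Z$, finite energy forces $\Theta_\nu(x,r)\to0$ as $r\to0$ for $\nu$-almost every $x$, which contradicts \eqref{upper}. Hence $s\in\Z$.

Suppose that $E$ is not $s$-rectifiable. Then $E'$ may be chosen purely unrectifiable. By Egorov's theorem and monotonicity, we may shrink $E'$ so that
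\begin{equation}\label{egorov}
\sup_{x\in E'}\int_0^{4\rho}\beta_\nu(x,r)^2\Theta_\nu(x,r)^2\frac{dr}r\to0\quad\text{as }\rho\to0.
\end{equation}
Fix $M>0$. Using \eqref{upper}, choose a ball $B=B(x_0,\rho)$ with $\nu(B)\geq c\rho^s$, where $\rho$ is so small that the supremum in \eqref{egorov} is at most $c_1M^2$. The rescaled measure
$$\nu'=(2\rho)^{-s}(\nu|B)(x_0+2\rho\,\cdot\,)$$
is supported in $B(0,1)$ and satisfies the hypothesis of Theorem \ref{reif}. Its total mass is at least $c$, and it vanishes on every $s$-rectifiable set. Thus $c\leq C_1M$, which is false for small $M$.
\end{proof}

\begin{thebibliography}{CMPT}

\bibitem[AT]{AT} J. Azzam and X. Tolsa, \emph{Characterization of $n$-rectifiability in terms of Jones' square function: Part II.} Geom. Funct. Anal. \textbf{25} (2015), 1371--1412.

\bibitem[BV]{BV} C. Bachoc and F. Vallentin, \emph{New upper bounds for kissing numbers from semidefinite programming.} J. Amer. Math. Soc. \textbf{21} (2008), 909--924.

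\bibitem[CMPT]{CMPT} V. Chousionis, J. Mateu, L. Prat and X. Tolsa, \emph{Calder\'on-Zygmund kernels and rectifiability in the plane.} Adv. Math. \textbf{231} (2012), 535--568.

\bibitem[DT]{DT} D. D\k{a}browski and X. Tolsa, \emph{The measures with $L^2$-bounded Riesz transform satisfying a subcritical Wolff-type energy condition.} arXiv:2106.00303.

\bibitem[Dav]{Dav} G. David, \emph{Wavelets and Singular Integrals on Curves and Surfaces.} Lecture Notes in Math. \textbf{1465}, Springer, 1991.

\bibitem[DS]{DS} G. David and S. Semmes, \emph{Singular integrals and rectifiable sets in $\R^n$: Beyond Lipschitz graphs.} Ast\'erisque \textbf{193} (1991).

\bibitem[EdNV]{EdNV} N. Edelen, A. Naber and D. Valtorta, \emph{Quantitative Reifenberg theorem for measures.} arXiv:1612.08052.

\bibitem[ENV]{ENV} V. Eiderman, F. Nazarov and A. Volberg, \emph{The $s$-Riesz transform of an $s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$.} J. Anal. Math. \textbf{122} (2014), 1--23.

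\bibitem[F]{F} H. M. Farag, \emph{The Riesz kernels do not give rise to higher dimensional analogues of the Menger-Melnikov curvature.} Publ. Mat. \textbf{43} (1999), 251--260.

\bibitem[G]{G} D. Girela-Sarri\'on, \emph{Geometric conditions for the $L^2$-boundedness of singular integral operators with odd kernels with respect to measures with polynomial growth in $\R^d$.} arXiv:1505.07264.

\bibitem[JN]{JN} B. Jaye and F. Nazarov, \emph{On the boundedness of non-integer dimension Calder\'on-Zygmund operators with antisymmetric kernels.} arXiv:1604.02014.

\bibitem[JNRT]{JNRT} B. Jaye, F. Nazarov, M. C. Reguera and X. Tolsa, \emph{The Riesz transform of codimension smaller than one and the Wolff energy.} Mem. Amer. Math. Soc. \textbf{266} (2020). arXiv:1602.02821.

\bibitem[JNT]{JNT} B. Jaye, F. Nazarov and X. Tolsa, \emph{The measures with an associated square function operator bounded in $L^2$.} Adv. Math. \textbf{339} (2018), 60--112. arXiv:1612.04754.

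\bibitem[Leg]{Leg} J.-C. L\'eger, \emph{Menger curvature and rectifiability.} Ann. of Math. (2) \textbf{149} (1999), 831--869.

\bibitem[MPV]{MPV} J. Mateu, L. Prat and J. Verdera, \emph{The capacity associated to signed Riesz kernels, and Wolff potentials.} J. Reine Angew. Math. \textbf{578} (2005), 201--223.

\bibitem[Mat]{Mat} P. Mattila, \emph{Geometry of Sets and Measures in Euclidean Spaces.} Cambridge University Press, 1995.

\bibitem[Mel]{Mel} M. S. Melnikov, \emph{Analytic capacity: a discrete approach and the curvature of measure.} Sb. Math. \textbf{186} (1995), 827--846.

\bibitem[NTV]{NTV} F. Nazarov, X. Tolsa and A. Volberg, \emph{The Riesz transform, rectifiability, and removability for Lipschitz harmonic functions.} Publ. Mat. \textbf{58} (2014), 517--532. arXiv:1212.5431.

\bibitem[O]{O} OpenAI, \emph{Riesz transforms and uniform rectifiability in higher codimension.} Preprint (September 2026), github.com/openai/math.

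\bibitem[Tol]{Tol} X. Tolsa, \emph{The measures with $L^2$-bounded Riesz transform and the Painlev\'e problem for Lipschitz harmonic functions.} Preprint (2021).

\bibitem[Vih]{Vih} M. Vihtil\"a, \emph{The boundedness of Riesz $s$-transforms of measures in $\R^n$.} Proc. Amer. Math. Soc. \textbf{124} (1996), 3797--3804.

\end{thebibliography}
\end{document}
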